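\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\Lev}{\mathcal{L}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf The Transportation Inequality for the Two Dimensional Log-Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two dimensional Coulomb gas in a radial, uniformly subharmonic potential satisfies Talagrand's transportation inequality for exchangeable laws, with the Gaussian constant. This holds for every number of particles and every inverse temperature $0<\beta\le2$, and so includes the complex Ginibre ensemble. The energy of the gas is not convex, and its plurisubharmonicity is used instead. In the same range of temperatures, for the quadratic potential, we show that the variance of the number of particles in a disc is at most proportional to the perimeter. We also obtain the sharp free transportation and Log-Sobolev inequalities for the circular law. Restricted to the real line, the first of these is the inequality of Biane and Voiculescu.
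\end{abstract}

\maketitle

A probability measure $\mu$ on $\R^d$ satisfies Talagrand's transportation inequality \cite{Ta} with constant $\rho>0$ if, for every probability measure $\nu$,
\begin{equation}\label{ei:T}
\rho\, W_2^2(\nu,\mu)\le H(\nu|\mu).
\end{equation}
Here $W_2$ is the quadratic Wasserstein distance and $H$ is the relative entropy. This is the case for $\mu=e^{-V}dx$ when $V-\rho|x|^2$ is convex. The inequality lies between those of Log-Sobolev and Poincar\'e, and it is equivalent to Gaussian concentration for all the powers of $\mu$ \cite{Go}.

In one dimensional free probability the entropy is replaced by the logarithmic energy with external field,
\begin{equation}\label{ei:E}
E_V(\nu)=\int V\,d\nu-\iint\log|x-y|\,\nu(dx)\nu(dy),
\end{equation}
and $\mu$ is replaced by the minimizer $\mu_V$ of $E_V$. The free transportation and Log-Sobolev inequalities go back to \cite{BV,HPU,Bi}. Ledoux and Popescu gave mass transportation proofs of them in \cite{LP1}, and showed in \cite{LP} that each implies the free Poincar\'e inequality. For convex $V$, all three are limits of the classical inequalities for the eigenvalues of a Hermitian random matrix. Those hold with good constants because $-\log|x-y|$ is convex on the half plane $x<y$; see also \cite{CL}.

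The energy \eqref{ei:E} is equally natural on $\C$, where it governs the eigenvalues of non-Hermitian matrices. The corresponding particle system is the two dimensional Coulomb gas, or one component plasma,
\begin{equation}\label{ei:P}
P(dz)=\frac1Z\prod_{j<k}|z_j-z_k|^\beta\,\prod_{j=1}^Ne^{-V(z_j)}\,dz,\qquad z\in\C^N .
\end{equation}
For $\beta=2$ and $V(z)=N|z|^2$ this is the law of the eigenvalues of a complex Ginibre matrix. In the plane the logarithm is harmonic, the Hessian of the energy is unbounded from below, and the convexity argument is lost.

The following is known. Bolley, Chafa\"i and Fontbona \cite{BCF} proved a Poincar\'e inequality for each fixed $N$. Chafa\"i, Hardy and Ma\"ida \cite{CHM} proved a transportation inequality for \eqref{ei:E} with the distance $W_1$. It gives concentration for the empirical measure, with an error of order $N\log N$ in the exponent. Berman \cite{Be} obtained sub-Gaussian bounds for linear statistics by methods of complex geometry. For $\beta$ of order $1/N$, inequalities which are uniform in $N$ were found recently in \cite{BM,Ro,GLNW}. At fixed temperature, Chafa\"i \cite{Ch} has just established the optimal Poincar\'e inequality for symmetric functions of the Ginibre ensemble, and Suzuki \cite{Su} a spectral gap for the unlabelled Ginibre dynamics. To our knowledge, no transportation inequality uniform in $N$ was available at any fixed $\beta>0$.

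Our main result, Theorem~\ref{t:T}, is that the gas behaves as if its energy were convex. If $0<\beta\le2$ and $V$ is radial with $\Delta V\ge4\rho$, then for every $N$ and every exchangeable $\nu$,
\begin{equation}\label{ei:main}
\rho\,W_2^2(\nu,P)\le H(\nu|P).
\end{equation}
The constant is optimal for $V=\rho|z|^2$. In particular every symmetric $1$-Lipschitz function $F$ of the particles sat\-is\-fies $P(F-\E F\ge r)\le e^{-\rho r^2}$.

The method also applies to an old question about charge fluctuations. Take $V=|z|^2$, so that the density of particles is of order $1/\beta$, and let $n(B_R)$ be the number of particles in a disc of radius $R$. Physicists predict that the variance of $n(B_R)$ grows like the perimeter \cite{MY}. They also predict that a deviation of size $R^\alpha$, $1\le\alpha\le2$, has probability $\exp(-cR^{3\alpha-2})$ \cite{JLM}. Such estimates are known in the determinantal case $\beta=2$. For general $\beta$, Lebl\'e \cite{Le} proved that the variance is $o(R^2)$. Theorem~\ref{t:n} gives both predicted upper bounds for all $\beta\le2$, and in particular
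\begin{equation}\label{ei:var}
\Var\, n(B_R)\le CR/\beta,\qquad R\ge1 .
\end{equation}

Finally, we establish the planar versions of the free inequalities. For $V=|z|^2$ the measure $\mu_V$ is the circular law, and Theorems~\ref{t:fT} and~\ref{t:fL} read
\begin{equation}\label{ei:free}
W_2^2(\nu,\mu_V)\ \le\ E_V(\nu)-E_V(\mu_V)\ \le\ \int\Big|\bar z-\int\frac{\nu(dw)}{z-w}\Big|^2\nu(dz).
\end{equation}
Both become equalities on a family of ellipses joining the circular law to the semicircular law.

The proof of \eqref{ei:main} rests on three observations. First, the configurations of distinct points form a pseudoconvex domain on which the interaction is pluriharmonic. Hence the interaction does not enter the curvature term of H\"ormander's $L^2$ estimate. Second, a symmetric, square integrable holomorphic function on this domain has no poles when $\beta\le2$. Together these facts give a Pr\'ekopa theorem for the gas, but only for functions invariant under rotations. Third, this restriction can be removed by taking many independent copies of the gas and rotating all of them by one common angle.

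Several ingredients are borrowed. The complex Pr\'ekopa theorem for rotation invariant weights is due to Berndtsson \cite{Bn}. We follow its derivation from H\"ormander's estimate by Cordero-Erausquin \cite{CE}. Positivity theorems of this type were applied to the Coulomb gas in \cite{Be}. The route from a $\db$ estimate to the Poincar\'e inequality for $\beta=2$ is that of \cite{Ch}. The passage from Pr\'ekopa type inequalities to infimum convolutions and to \eqref{ei:T} comes from \cite{Ma,BG}.

We do not prove a Log-Sobolev inequality for the gas at finite $N$, and the second inequality in \eqref{ei:free} has a separate proof. The cases of $\beta>2$ and of non-radial $V$ are also left open.

The paper is arranged as follows. Section~\ref{s:1} contains the notation and two lemmas of complex analysis. Section~\ref{s:2} turns them into variance estimates. The transportation inequality is proved in Section~\ref{s:3}, and the fluctuations of the number of particles are treated in Section~\ref{s:4}. Section~\ref{s:5} deals with the free inequalities.

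\section{Preliminaries}\label{s:1}

Throughout, $0<\beta\le2$. We write $\partial_j=\partial/\partial z_j$ and $\db_j=\partial/\partial\bar z_j$, and $dz$ is the Lebesgue measure. The Levi form of a real function $\Psi$ is
\[
\Lev_\Psi(\xi)=\sum_{j,k}(\partial_j\db_k\Psi)\,\xi_j\bar\xi_k ,
\]
and $\Psi$ is plurisubharmonic if $\Lev_\Psi\ge0$. Convex functions are plurisubharmonic.

\begin{definition}
Let $\rho>0$. A potential $V:\C\to\R$ is \emph{$\rho$-admissible} if it is smooth, depends only on $|z|$, and satisfies $\Delta V\ge4\rho$.
\end{definition}

Such a potential need not be convex. The mean value inequality gives $V(z)\ge V(0)+\rho|z|^2$, so \eqref{ei:P} is well defined.

We will need $n$ independent copies of the gas. Set $m=nN$ and write the points of $\C^m$ as $z=(z^1,\dots,z^n)$, with blocks $z^i\in\C^N$. Let $\Omega\subset\C^m$ be the set where the $N$ coordinates in each block are distinct. On $\Omega$ we have $P^{\otimes n}=e^{-\Phi}dz$ with $\Phi$ smooth. The logarithm of the modulus of a nonvanishing holomorphic function has zero Levi form. Therefore
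\begin{equation}\label{e:levi}
\Lev_\Phi(\xi)=\frac14\sum_{j=1}^m\Delta V(z_j)|\xi_j|^2\ge\rho|\xi|^2\qquad\text{on }\Omega .
\end{equation}

A function on $\C^m$ is called \emph{symmetric} if it is invariant under the permutations of coordinates inside each block. It is called \emph{circled} if it is invariant under $z\mapsto e^{i\theta}z$, with the same $\theta\in\R$ for all $m$ coordinates. The function $\Phi$ has both properties.

The first lemma is the source of the restriction on $\beta$.

\begin{lemma}\label{l:ext}
A symmetric holomorphic function $h$ on $\Omega$ which belongs to $L^2(P^{\otimes n})$ extends to an entire function.
\end{lemma}

\begin{proof}
The complement of $\Omega$ is a finite union of hyperplanes $\{z_j=z_k\}$. Near a point lying on exactly one of them, use the coordinate $\zeta=z_j-z_k$, and let $w$ consist of $z_j+z_k$ and the remaining coordinates. On a small polydisc the density of $P^{\otimes n}$ is comparable to $|\zeta|^\beta$, and $h$ has a Laurent expansion $\sum_ph_p(w)\zeta^p$. By symmetry only even $p$ occur. By orthogonality on circles,
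\[
\sum_p\int|h_p(w)|^2dw\int_0^{r_0}r^{2p+\beta+1}dr<\infty .
\]
Since $\beta\le2$, the last integral diverges for all $p\le-2$. So there are no negative powers, and $h$ extends across the hyperplane near this point. What remains is a finite union of subspaces of complex codimension at least two, which is removable.
\end{proof}

The second lemma is H\"ormander's estimate. We keep a term which is usually discarded and which will be needed in Section~\ref{s:4}. For a probability measure $\pi=e^{-\Psi}dz$ on $\Omega$, let $A^2(\pi)$ be the closed subspace of $L^2(\pi)$ of functions holomorphic on $\Omega$. Let
\[
\delta_jb=\partial_jb-b\,\partial_j\Psi
\]
be the formal adjoint of $-\db_j$ in $L^2(\pi)$.

\begin{lemma}[H\"ormander]\label{l:H}
Let $\Psi$ be smooth and plurisubharmonic on $\Omega$, and let $f\in C^\infty(\Omega)\cap L^2(\pi)$. Assume that
\begin{equation}\label{e:dec}
\db_jf=v_j+\delta_jb_j\quad(1\le j\le m),\qquad \Big|\sum_jv_j\bar\xi_j\Big|^2\le w\,\Lev_\Psi(\xi)\quad(\xi\in\C^m),
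\end{equation}
where $b_j\in C_c^\infty(\Omega)$ and $w\ge0$ is measurable. Then
\begin{equation}\label{e:M}
\inf_{h\in A^2(\pi)}\int|f-h|^2d\pi\ \le\ M:=\int\Big(w+\sum_j|b_j|^2\Big)d\pi .
\end{equation}
\end{lemma}

\begin{proof}
Assume $M<\infty$. The function $|z|^2+\sum|z_j-z_k|^{-2}$, summed over the pairs in a common block, is a smooth strictly plurisubharmonic exhaustion of $\Omega$. Let $\Omega'$ be a regular sublevel set containing the supports of the $b_j$. We work in $L^2(\Omega',\pi)$.

We use two facts from \cite[Propositions 2.1.1 and 2.1.2]{Ho}. The forms $\alpha=\sum\alpha_jd\bar z_j$ in the domain of $\db^*$ which are $C^1$ up to the boundary are dense in $\mathrm{Dom}\,\db\cap\mathrm{Dom}\,\db^*$ for the graph norm. Since $\Omega'$ is pseudoconvex, these forms satisfy
\[
\int_{\Omega'}\Big(\Lev_\Psi(\alpha)+\sum_{j,k}|\db_k\alpha_j|^2\Big)d\pi\le\|\db\alpha\|^2+\|\db^*\alpha\|^2 .
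\]
For such a form, $\langle\db f,\alpha\rangle=\sum_j\langle v_j,\alpha_j\rangle-\sum_j\langle b_j,\db_j\alpha_j\rangle$. The Cauchy--Schwarz inequality gives
\[
|\langle\db f,\alpha\rangle|^2\le M\big(\|\db\alpha\|^2+\|\db^*\alpha\|^2\big),
\]
and this extends to $\mathrm{Dom}\,\db\cap\mathrm{Dom}\,\db^*$ by density.

For any $\alpha\in\mathrm{Dom}\,\db^*$, projecting $\alpha$ on $\ker\db$ changes neither $\langle\db f,\alpha\rangle$ nor $\db^*\alpha$. Hence $|\langle\db f,\alpha\rangle|^2\le M\|\db^*\alpha\|^2$. By the Hahn--Banach theorem there is $u$ on $\Omega'$ with $\db u=\db f$ and $\|u\|^2\le M$. Let $\Omega'$ increase to $\Omega$ and take a weak limit $u$. Then $h=f-u$ belongs to $A^2(\pi)$ and gives \eqref{e:M}.
\end{proof}

\section{Poincar\'e's Inequality and Variance Estimates}\label{s:2}

In this section we show that the left hand side of \eqref{e:M} controls the variance. We need this for a class of perturbations of the gas as well.

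\begin{proposition}\label{p:var}
Let $\pi=e^{-\Psi}dz$ be the probability measure proportional to $e^uP^{\otimes n}$, where $u$ is smooth, bounded, symmetric and circled on $\C^m$. Assume that $\Psi$ is plurisubharmonic on $\Omega$. Let $f$ be a real symmetric function satisfying the hypotheses of Lemma~\ref{l:H}. Then
\[
\Var_\pi(f)\le2M .
\]
If $f$ is also circled, then $\Var_\pi(f)\le M$.
\end{proposition}

\begin{proof}
Assume that $\int f\,d\pi=0$, and let $h$ be the orthogonal projection of $f$ on $A^2(\pi)$. Permutations inside the blocks and rotations act unitarily on $L^2(\pi)$ and preserve $A^2(\pi)$, so they commute with the projection. Thus $h$ is symmetric, and it is entire by Lemma~\ref{l:ext}. Averaging over rotations gives
\[
h(0)=\int h\,d\pi=\int f\,d\pi=0,\qquad \int h^2d\pi=h(0)^2=0 .
\]

If $f$ is circled, so is $h$. Then $h=h(0)=0$, and Lemma~\ref{l:H} gives $\|f\|^2\le M$.

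In general $h$ and $\bar h$ are orthogonal. Since $f$ is real, $\langle f,\bar h\rangle=\langle f,h\rangle=\|h\|^2$. Bessel's inequality yields $2\|h\|^2\le\|f\|^2$, and therefore $\|f\|^2\le2\|f-h\|^2\le2M$.
\end{proof}

Take $n=1$, $u=0$ and $b_j=0$. By \eqref{e:levi} we may choose $w=\rho^{-1}\sum_j|\db_jf|^2=|\nabla f|^2/4\rho$. This gives the following statement, which for the Ginibre ensemble is the theorem of \cite{Ch}.

\begin{theorem}\label{t:P}
Let $0<\beta\le2$ and let $V$ be $\rho$-admissible. For every $N$ and every smooth, real, symmetric $f\in L^2(P)$,
\begin{equation}\label{e:P}
2\rho\,\Var_P(f)\le\int|\nabla f|^2dP .
\end{equation}
\end{theorem}

\begin{remark}\label{r:nec}
Let $V=|z|^2$. Symmetry cannot be dropped, because $f=\re z_1$ has variance $\frac12+\frac{\beta(N-1)}8$. Some restriction on $\beta$ is needed as well. For $N=2$ write $z_1-z_2=\sqrt2\,re^{i\theta}$, and let $a>0$ solve $a(a+\beta)=4$. The symmetric function $r^a\cos2\theta$ is an eigenfunction of the Dirichlet form in \eqref{e:P}, with eigenvalue $2a$. This is smaller than $2$ when $\beta>3$, and it tends to $0$ as $\beta\to\infty$.
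\end{remark}

\section{The Transportation Inequality}\label{s:3}

A probability measure on $\C^N$ is \emph{exchangeable} if it is invariant under permutations of the coordinates. The distance $W_2$ is taken with respect to the Euclidean norm of $\C^N$. The main result of the paper is the following.

\begin{theorem}\label{t:T}
Let $0<\beta\le2$ and let $V$ be $\rho$-admissible. For every $N\ge1$ and every exchangeable probability measure $\nu$ on $\C^N$,
\begin{equation}\label{e:T}
\rho\,W_2^2(\nu,P)\le H(\nu|P).
\end{equation}
If $V=\rho|z|^2$, equality holds when $\nu$ is the translate of $P$ by a vector $(a,\dots,a)$.
\end{theorem}

For a bounded function $g$ on a Euclidean space, set
\[
(Qg)(z)=\inf_y\big\{g(y)+\rho|z-y|^2\big\}.
\]
In \cite{LP} the Poincar\'e inequality is obtained from the transportation inequality by expanding a free energy along $t\mapsto Q(tg)$ to second order at $t=0$. We go in the opposite direction, and control the second derivative at every $t$.

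\begin{proposition}\label{p:circ}
For every $n$ and every bounded, continuous, symmetric and circled function $g$ on $\C^{nN}$,
\begin{equation}\label{e:circ}
\log\int e^{Qg}\,dP^{\otimes n}\le\int g\,dP^{\otimes n}.
\end{equation}
\end{proposition}

\begin{proof}
For $t\in\R$ put $u(t,z)=Q(tg)(z)$. This function is symmetric and circled in $z$, and $|u|\le|t|\,\|g\|_\infty$. Moreover
\[
\rho|z|^2-u(t,z)=\sup_y\big\{2\rho\,\re\langle z,y\rangle-\rho|y|^2-tg(y)\big\}
\]
is jointly convex in $(t,z)$, being a supremum of affine functions. In particular $u$ is continuous. We claim that
\[
\Lambda(t)=\log\int e^{u(t,\cdot)}dP^{\otimes n}
\]
is concave.

Convolve $u$ with a smooth compactly supported probability density which is a function of $(t,|z|)$. This preserves both invariances and the convexity of $\rho|z|^2-u$. As the kernel shrinks, the convolutions converge to $u$ pointwise, and boundedly for each $t$. For the claim we may therefore assume that $u$ is smooth, and that $u$ and its $t$-derivatives $\dot u,\ddot u$ are bounded in $z$, locally uniformly in $t$.

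Let $\pi_t=e^{-\Psi_t}dz$ be the probability measure proportional to $e^{u(t,\cdot)}P^{\otimes n}$. Then
\begin{equation}\label{e:second}
\Lambda''(t)=\int\ddot u\,d\pi_t+\Var_{\pi_t}(\dot u).
\end{equation}
Write $\varphi=\rho|z|^2-u$. Up to a constant, $\Psi_t=\varphi(t,\cdot)+(\Phi-\rho|z|^2)$. By \eqref{e:levi},
\[
\Lev_{\Psi_t}\ge\Lev_{\varphi(t,\cdot)}\ge0\qquad\text{on }\Omega .
\]
The convex function $(\tau,z)\mapsto\varphi(\re\tau,z)$ is plurisubharmonic on $\C^{1+m}$. This means that for all $(\sigma,\xi)\in\C^{1+m}$,
\[
-\tfrac14\ddot u\,|\sigma|^2-\re\Big(\sigma\sum_j(\db_j\dot u)\bar\xi_j\Big)+\Lev_{\varphi(t,\cdot)}(\xi)\ge0 .
\]
Optimizing in $\sigma$, we find that $-\ddot u\ge0$ and
\[
\Big|\sum_j(\db_j\dot u)\bar\xi_j\Big|^2\le(-\ddot u)\,\Lev_{\Psi_t}(\xi).
\]
So \eqref{e:dec} holds for $f=\dot u$, with $b_j=0$ and $w=-\ddot u$. Since $\dot u$ is symmetric and circled, Proposition~\ref{p:var} shows that \eqref{e:second} is nonpositive. This proves the claim.

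Return to the original $u$. We have $\Lambda(0)=0$ and $u(t,\cdot)\le tg$. For $0<t\le1$, concavity gives
\[
\Lambda(1)\le\frac{\Lambda(t)}t\le\frac1t\log\int e^{tg}dP^{\otimes n}.
\]
Letting $t\to0$ yields \eqref{e:circ}.
\end{proof}

Inequality \eqref{e:circ} holds for all $n$ with the same constant, whereas being circled is a constraint involving a single angle. For large $n$ its cost is negligible.

\begin{proof}[Proof of Theorem~\ref{t:T}]
Let $g$ be bounded, continuous and symmetric on $\C^N$, but not necessarily circled. On $\C^{nN}$ define
\[
G_n(z)=\max_{\theta\in[0,2\pi]}\ \sum_{k=1}^ng(e^{i\theta}z^k).
\]
This function satisfies the hypotheses of Proposition~\ref{p:circ}. Since $G_n(z)\ge\sum_kg(z^k)$ and the cost is additive, $QG_n(z)\ge\sum_kQg(z^k)$. Consequently
\[
\log\int e^{Qg}dP\le\frac1n\log\int e^{QG_n}dP^{\otimes n}\le\frac1n\int G_n\,dP^{\otimes n}.
\]
Under $P^{\otimes n}$, the functions $\theta\mapsto g(e^{i\theta}z^k)$ are independent, identically distributed and bounded random elements of $C([0,2\pi])$. As $P$ is rotation invariant, their mean is the constant function $\int g\,dP$. By the law of large numbers in this separable Banach space, the right hand side tends to $\int g\,dP$. Thus
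\begin{equation}\label{e:dual}
\log\int e^{Qg}dP\le\int g\,dP .
\end{equation}

By Kantorovich duality \cite[Theorem 1.3]{Vi}, $\rho W_2^2(\nu,P)$ is the supremum of $\int f\,d\nu-\int g\,dP$ over bounded continuous pairs with $f(x)-g(y)\le\rho|x-y|^2$. Averaging $f$ and $g$ over permutations preserves this constraint. It also preserves both integrals, because $\nu$ and $P$ are exchangeable. We may therefore take $g$ symmetric. Since $f\le Qg$, the variational formula for the entropy and \eqref{e:dual} give
\[
\int f\,d\nu\le H(\nu|P)+\log\int e^fdP\le H(\nu|P)+\int g\,dP .
\]
This proves \eqref{e:T}. If $V=\rho|z|^2$, translation by $(a,\dots,a)$ leaves the interaction unchanged, and both sides of \eqref{e:T} equal $\rho N|a|^2$.
\end{proof}

\begin{corollary}\label{c:conc}
Under the hypotheses of Theorem~\ref{t:T}, inequality \eqref{e:dual} holds for every bounded symmetric Borel function $g$. Every symmetric $1$-Lipschitz function $F:\C^N\to\R$ satisfies
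\begin{equation}\label{e:conc}
P\big(F-\E F\ge r\big)\le e^{-\rho r^2},\qquad r\ge0 .
\end{equation}
\end{corollary}

\begin{proof}
The function $Qg$ is bounded, symmetric and upper semicontinuous. Let $\nu$ be proportional to $e^{Qg}P$. Then
\[
\int Qg\,d\nu-\int g\,dP\le\rho W_2^2(\nu,P)\le H(\nu|P)=\int Qg\,d\nu-\log\int e^{Qg}dP ,
\]
which is \eqref{e:dual}. If $F$ is bounded, then $Q(tF)\ge tF-t^2/4\rho$, so $\E e^{t(F-\E F)}\le e^{t^2/4\rho}$. This extends to unbounded $F$ by truncation. Markov's inequality with $t=2\rho r$ gives \eqref{e:conc}.
\end{proof}

\begin{remark}
Let $L_N$ be the empirical spectral measure of a complex Ginibre matrix with entries of variance $1/N$, so that $\rho=N$. Let $\mu$ be the circular law. The distance $W_2(L_N,\mu)$ is a symmetric $N^{-1/2}$-Lipschitz function of the eigenvalues. Hence, for all $N$ and all $r\ge0$,
\[
P\big(|W_2(L_N,\mu)-\E W_2(L_N,\mu)|\ge r\big)\le2e^{-N^2r^2}.
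\]
For Hermitian matrices such a bound follows from Gaussian concentration and the Hoffman--Wielandt inequality. That route is closed here, since the spectrum of a non-normal matrix is not a Lipschitz function of its entries.
\end{remark}

\section{Fluctuations of the Number of Particles}\label{s:4}

In this section $V=|z|^2$ and there is only one copy of the gas. For a Borel set $A\subset\C$ we write $n(A)=\#\{j:z_j\in A\}$. The letters $C,C',C_0$ denote universal constants.

\begin{theorem}\label{t:n}
Let $0<\beta\le2$ and $N\ge1$, and let $B_R$ be any disc of radius $R\ge1$. Then
\begin{equation}\label{e:perim}
\Var_P\,n(B_R)\le\frac{CR}\beta .
\end{equation}
Moreover, for $1\le L\le R$,
\begin{equation}\label{e:JLM}
P\Big(|n(B_R)-\E n(B_R)|\ge\frac{2C_0RL}\beta\Big)\le2\exp\Big(-\frac{C_0RL^3}\beta\Big).
\end{equation}
\end{theorem}

The choice $L=R^{\alpha-1}$ gives the exponent $R^{3\alpha-2}$ of \cite{JLM}. We first need an upper bound on the density of particles. Such bounds are known for all $\beta$ by the isotropic averaging method of Thoma \cite{Th}. We include a short version of the argument to keep track of $\beta$.

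\begin{lemma}\label{l:dens}
Every disc $D$ of diameter $1$ satisfies $\E n(D)\le C/\beta$.
\end{lemma}

\begin{proof}
Let $S\le N$ be the supremum of $\E n(D)$ over these discs. Given $z_2,\dots,z_N$, the density of $z_1$ is proportional to $p(z)=e^{-|z|^2}\prod_{j\ge2}|z-z_j|^\beta$.

Suppose that at least $k$ of the points $z_2,\dots,z_N$ lie within distance $1$ of $z$. For $2\le r\le3$, the mean of $\log p$ on the circle of center $z$ and radius $r$ is then at least $\log p(z)-9+k\beta\log2$. By Jensen's inequality,
\[
p(z)\le C\,2^{-k\beta}\int_{|\zeta-z|\le3}p(\zeta)\,d\zeta .
\]
This applies to $z=z_1$ on the event $\{z_1\in D,\ n(D)>k\}$. Let $D'$ be the disc of radius $4$ concentric with $D$. Integrating, we obtain
\[
\E\big[n(D)\mathbf 1_{n(D)>k}\big]=N\,P\big(z_1\in D,\ n(D)>k\big)\le C\,2^{-k\beta}\,\E n(D')\le C'2^{-k\beta}S .
\]
Hence $S\le k+C'2^{-k\beta}S$. It suffices to take for $k$ the least positive integer with $C'2^{-k\beta}\le1/2$.
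\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:n}]
Let $a$ be the center of $B_R$, and let $B_r$ be the concentric disc of radius $r$. By Lemma~\ref{l:dens} and a covering argument,
\begin{equation}\label{e:ann}
\E n(B_{R+L}\setminus B_{R-L})\le C_0RL/\beta,\qquad 1\le L\le R.
\end{equation}
On $\C$, with $\rho=1$, we have
\[
Q(L^2\mathbf 1_{B_{R+L}})\ge L^2\mathbf 1_{B_R},\qquad Q(-L^2\mathbf 1_{B_{R-L}})\ge-L^2\mathbf 1_{B_R}.
\]
The operator $Q$ acts term by term on sums of functions of one particle. Therefore Corollary~\ref{c:conc} gives
\[
\E e^{L^2n(B_R)}\le e^{L^2\E n(B_{R+L})},\qquad \E e^{-L^2n(B_R)}\le e^{-L^2\E n(B_{R-L})}.
\]
Now \eqref{e:JLM} follows from \eqref{e:ann} and Markov's inequality.

For \eqref{e:perim} the Poincar\'e inequality cannot be applied directly, since $n(B_R)$ is discontinuous. We absorb the singular part of its derivative in the terms $\delta_jb_j$ of Lemma~\ref{l:H}.

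Put $s(z)=|z-a|-R$ and $\omega(z)=(z-a)/|z-a|$. Fix a smooth function $\eta$ supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$, and let $\kappa=\eta(s)\omega^2$. Then $|\kappa|+|\nabla\kappa|\le C$. For $0<\epsilon<1/4$ let $g=\gamma(s)$, where $\gamma:\R\to[0,1]$ is smooth, equals $1$ on $(-\infty,-\epsilon]$ and vanishes on $[\epsilon,\infty)$. Since $\db s=\omega/2$ and $\partial s=\bar\omega/2$,
\[
\db g=\kappa\,\partial g=\partial(\kappa g)-g\,\partial\kappa .
\]
Hence $f=\sum_jg(z_j)$ satisfies $\db_jf=v_j+\delta_jb_j$, where
\[
b_j=(\kappa g)(z_j),\qquad v_j=g(z_j)\big(\kappa(z_j)\,\partial_j\Phi-\partial\kappa(z_j)\big)=-g(z_j)\,\delta_j[\kappa(z_j)] .
\]
No derivative of $g$ appears in $b_j$ or $v_j$.

The functions $b_j$ are not compactly supported in $\Omega$, so we cut them off. As $\beta>0$, we have $\partial_j\Phi\in L^2(P)$. Let $\chi_l\in C_c^\infty(\Omega)$ be standard cutoffs at distance $1/l$ from the hyperplanes $z_j=z_k$ and at $|z|=l$. Then $0\le\chi_l\le1$ and $\chi_l\to1$ on $\Omega$. For fixed $N$, $\int|\nabla\chi_l|^2dP=O(l^{-\beta})$. Replacing $b_j$ by $\chi_lb_j$ replaces $v_j$ by
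\[
\chi_lv_j+(1-\chi_l)\db_jf-b_j\partial_j\chi_l ,
\]
which tends to $v_j$ in $L^2(P)$. Here $\Lev_\Phi(\xi)=|\xi|^2$, so Proposition~\ref{p:var} gives in the limit
\begin{equation}\label{e:vf}
\Var_P(f)\le2\sum_j\E\big(|b_j|^2+|v_j|^2\big)\le2\sum_j\E\big(|\kappa(z_j)|^2+|\delta_j[\kappa(z_j)]|^2\big).
\end{equation}

On $\Omega$ we have $\delta_j\db_j-\db_j\delta_j=\partial_j\db_j\Phi=1$. Thus
\[
\E|\delta_jb|^2=\E|\db_jb|^2+\E|b|^2
\]
for $b\in C_c^\infty(\Omega)$. Using the same cutoffs, this identity also holds for $b=\kappa(z_j)$. The right hand side of \eqref{e:vf} is therefore at most $C\,\E n(B_{R+1}\setminus B_{R-1})$, uniformly in $\epsilon$. Let $\epsilon\to0$ and apply \eqref{e:ann} with $L=1$.
\end{proof}

\section{The Free Functional Inequalities in the Plane}\label{s:5}

We now turn to the energy \eqref{ei:E} on $\C$. It is understood as the double integral of the kernel $\frac12V(x)+\frac12V(y)-\log|x-y|$, which is bounded from below. It has a unique minimizer $\mu_V$, and this measure has compact support \cite{ST}. We write
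\[
\Sigma(\nu)=\iint\log|x-y|\,\nu(dx)\nu(dy).
\]
For $V=|z|^2$, the measure $\mu_V$ is uniform on the unit disc and $E_V(\mu_V)=3/4$.

The transportation inequality follows from Theorem~\ref{t:T} by random matrix approximation, as it does on the line in \cite{HPU}.

\begin{theorem}\label{t:fT}
If $V$ is $\rho$-admissible, then for every probability measure $\nu$ on $\C$,
\begin{equation}\label{e:fT}
\rho\,W_2^2(\nu,\mu_V)\le E_V(\nu)-E_V(\mu_V).
\end{equation}
\end{theorem}

\begin{proof}
Let $P_N$ be the gas with $\beta=2$ and potential $NV$. Let $Z_N$ be its normalizing constant and $\mu_N$ the law of one particle. It is classical that $N^{-2}\log Z_N\to-E_V(\mu_V)$ and that $\mu_N\to\mu_V$ weakly; see for instance \cite{HM}.

Suppose first that $\nu$ has a bounded density $p$ with compact support. Every coupling of $\nu^{\otimes N}$ and $P_N$ induces $N$ couplings of $\nu$ and $\mu_N$. As $NV$ is $N\rho$-admissible, Theorem~\ref{t:T} gives
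\[
\rho N^2W_2^2(\nu,\mu_N)\le H(\nu^{\otimes N}|P_N)=N\!\int\log p\,d\nu+N^2\!\int V d\nu-N(N-1)\Sigma(\nu)+\log Z_N .
\]
Divide by $N^2$ and use the lower semicontinuity of $W_2$ under weak convergence. This proves \eqref{e:fT} for such $\nu$.

If $\nu$ only has compact support, convolve it with the uniform law on a small disc. This does not decrease $\Sigma$, because the logarithm is subharmonic, and $\int Vd\nu$ is recovered as the disc shrinks. Finally, a general $\nu$ is the weak limit of its normalized restrictions to large discs, whose energies tend to $E_V(\nu)$ by monotone convergence.
\end{proof}

\begin{remark}
Take $V=|z|^2$, and let $\nu$ be carried by $\R$ with finite second moment $m_2$. Let $\alpha$ be the semicircular law on $[-2,2]$, which is the law of $2\,\re z$ under $\mu_V$. Let $K$ be the largest value of $\E[XS]$ with $X\sim\nu$ and $S\sim\alpha$. Then
\[
W_2^2(\nu,\mu_V)=m_2+\tfrac12-K,\qquad W_2^2(\nu,\alpha)=m_2+1-2K .
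\]
So \eqref{e:fT} becomes
\[
\tfrac12W_2^2(\nu,\alpha)\le E_{x^2/2}(\nu)-E_{x^2/2}(\alpha).
\]
This is exactly the inequality of \cite{BV}. By \cite{LP}, it implies the one dimensional free Poincar\'e inequality for $\alpha$.
\end{remark}

For the Log-Sobolev inequality, the Hilbert transform is replaced by the Cauchy transform $C\nu(z)=\int(z-w)^{-1}\nu(dw)$. We identify measures with their densities. Convolution with $1/|z|$ maps $L^{4/3}(\C)$ into $L^4(\C)$, so
\[
I(\nu)=\int|C\nu|^2d\nu
\]
is finite for every probability density $\nu\in L^2(\C)$.

\begin{theorem}\label{t:fL}
Let $V=|z|^2$. If $\nu$ has a square integrable density and a finite second moment, then
\begin{equation}\label{e:fL}
E_V(\nu)-E_V(\mu_V)\le\int|C\nu(z)-\bar z|^2\,\nu(dz).
\end{equation}
\end{theorem}

The proof applies the maximum principle to the first variation of a penalized functional. This device is borrowed from the work of Eiderman, Nazarov and Volberg on Riesz transforms \cite{ENV}. Related inequalities on closed manifolds are studied in \cite{BoV}.

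\begin{proof}
By symmetrization, $\int z\,C\nu(z)\,\nu(dz)=1/2$. Expanding the square shows that \eqref{e:fL} is equivalent to
\begin{equation}\label{e:stam}
I(\nu)+\Sigma(\nu)\ge\tfrac14 .
\end{equation}
Fix $\epsilon>0$. On probability densities $p\in L^2$ with finite second moment $m_2(p)$, consider
\[
J(p)=I(p)+\Sigma(p)+\epsilon\|p\|_2^2+\epsilon\, m_2(p).
\]
It is enough to prove that $\inf J\ge1/4$ for each $\epsilon$.

\emph{Existence of a minimizer.} The negative part of $\log|z|$ is in $L^2$, so $\Sigma(p)\ge-c\|p\|_2$. Along a minimizing sequence $p_k$, both $\|p_k\|_2$ and $m_2(p_k)$ are therefore bounded. We may assume that $p_k$ converges to a probability density $p$, weakly in $L^2$ and against bounded continuous functions.

The kernel $1/z$ is the sum of a bounded continuous function and a function of arbitrarily small $L^{4/3}$ norm. By Young's inequality, $Cp_k\to Cp$ in $L^4$ of every disc, whence $I(p)\le\liminf I(p_k)$. Similarly, $\log|z|$ is the sum of a continuous function bounded from below and a function of arbitrarily small $L^2$ norm, whence $\Sigma(p)\le\liminf\Sigma(p_k)$. The other two terms of $J$ are also lower semicontinuous. So $p$ minimizes $J$.

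\emph{First variation.} Put $h=Cp$, and define
\[
U(z)=\int\log|z-w|\,p(w)\,dw,\qquad A(z)=2\,\re\int\frac{\overline{h(w)}\,p(w)}{w-z}\,dw,\qquad F=|h|^2+A+2U .
\]
Compare $p$ with $(1+t\psi)p$, where $\psi$ is bounded and $\int\psi p=0$. This yields a constant $\lambda$ such that
\begin{equation}\label{e:EL}
F+2\epsilon p+\epsilon|z|^2=\lambda\qquad\text{almost everywhere on }\{p>0\}.
\end{equation}
Since $\int Ap=2I(p)$, integration against $p$ gives
\[
\lambda=3I(p)+2\Sigma(p)+2\epsilon\|p\|_2^2+\epsilon\,m_2(p).
\]
Comparing $p$ with its dilations $s^{-2}p(z/s)$ gives
\[
I(p)+\epsilon\|p\|_2^2=\tfrac12+\epsilon\,m_2(p).
\]
These two identities combine into
\begin{equation}\label{e:lam}
2J(p)=\lambda-\tfrac12+\epsilon\|p\|_2^2 .
\end{equation}
It remains to show that $\lambda\ge1$.

\emph{Regularity.} The function $U$ is continuous and bounded from below. Since $\bar hp\in L^{4/3}$, we have $A\in L^4$. By \eqref{e:EL}, $p\le c(1+|A|)$, so $\int p^3\le c^2\int(1+|A|)^2p<\infty$. The Cauchy transform of a function in $L^1\cap L^3$ is bounded and continuous. This applies first to $h$ and then to $A$. Now \eqref{e:EL} shows that the support $K$ of $p$ is compact, and that the continuous function $F$ satisfies $F\le\lambda$ on $K$.

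\emph{Maximum principle.} Let
\[
G=1+\log|h|^2+A+2U .
\]
This function is upper semicontinuous, and $G\le F$ because $1+\log x\le x$. On the unbounded component $D$ of $\C\setminus K$, the functions $A$ and $U$ are harmonic and $h$ is holomorphic. So $G$ is subharmonic on $D$. As $z\to\infty$,
\[
zh(z)\to1,\qquad U(z)-\log|z|\to0,\qquad A(z)\to0 .
\]
Hence $G$ extends to a subharmonic function on $D\cup\{\infty\}$ with $G(\infty)=1$. By the maximum principle,
\[
1\le\sup_{\partial D}G\le\sup_KF\le\lambda .
\]
Together with \eqref{e:lam}, this gives $J(p)\ge1/4$.
\end{proof}

\begin{remark}
For $0\le\tau<1$, let $\nu_\tau$ be the image of the circular law under $z\mapsto z+\tau\bar z$. It is uniform on the ellipse with semi-axes $1\pm\tau$. One has $\Sigma(\nu_\tau)=-1/4$, and $C\nu_\tau(z)=(\bar z-\tau z)/(1-\tau^2)$ on the ellipse. The three quantities in \eqref{ei:free} are then all equal to $\tau^2/2$. Thus both inequalities are sharp. As $\tau\to1$, the measure $\nu_\tau$ tends to the semicircular law.
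\end{remark}

\begin{remark}
Optimizing \eqref{e:stam} over dilations gives the scale invariant form $2I(\nu)\,e^{2\Sigma(\nu)}\ge e^{-1/2}$. Theorems~\ref{t:T} and~\ref{t:fL} suggest that the Ginibre ensemble satisfies the Log-Sobolev inequality for symmetric functions, with the Gaussian constant. Our argument does not reach this. Proposition~\ref{p:var} applies to perturbations $e^uP$ whose weight remains plurisubharmonic. That is automatic when $u$ is an infimum convolution, but it fails for a general density.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BM} S. Becker and A. Menegaki, \emph{Spectral gaps for mean-field Coulomb gases}, arXiv:2608.21215.

\bibitem{Be} R. J. Berman, \emph{Sharp deviation inequalities for the 2D Coulomb gas and K\"ahler--Einstein metrics, I}, preprint, 2019.

\bibitem{Bn} B. Berndtsson, \emph{Prekopa's theorem and Kiselman's minimum principle for plurisubharmonic functions}, Math. Ann. 312 (1998), 785--792.

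\bibitem{Bi} P. Biane, \emph{Logarithmic Sobolev inequalities, matrix models and free entropy}, Acta Math. Sin. (Engl. Ser.) 19 (2003), 497--506.

\bibitem{BV} P. Biane and D. Voiculescu, \emph{A free probability analogue of the Wasserstein metric on the trace-state space}, Geom. Funct. Anal. 11 (2001), 1125--1138.

\bibitem{BG} S. G. Bobkov and F. G\"otze, \emph{Exponential integrability and transportation cost related to logarithmic Sobolev inequalities}, J. Funct. Anal. 163 (1999), 1--28.

\bibitem{BCF} F. Bolley, D. Chafa\"i and J. Fontbona, \emph{Dynamics of a planar Coulomb gas}, Ann. Appl. Probab. 28 (2018), 3152--3183.

\bibitem{BoV} S. Boufad\`ene and F.-X. Vialard, \emph{On the global convergence of Wasserstein gradient flow of the Coulomb discrepancy}, preprint, 2023.

\bibitem{Ch} D. Chafa\"i, \emph{An optimal Poincar\'e inequality for the complex Ginibre log-gas}, arXiv:2608.19358.

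\bibitem{CHM} D. Chafa\"i, A. Hardy and M. Ma\"ida, \emph{Concentration for Coulomb gases and Coulomb transport inequalities}, J. Funct. Anal. 275 (2018), 1447--1483.

\bibitem{CL} D. Chafa\"i and J. Lehec, \emph{On Poincar\'e and logarithmic Sobolev inequalities for a class of singular Gibbs measures}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2256, Springer, 2020.

\bibitem{CE} D. Cordero-Erausquin, \emph{On Berndtsson's generalization of Pr\'ekopa's theorem}, Math. Z. 249 (2005), 401--410.

\bibitem{ENV} V. Eiderman, F. Nazarov and A. Volberg, \emph{The $s$-Riesz transform of an $s$-dimensional measure in $\R^2$ is unbounded for $1<s<2$}, J. Anal. Math. 122 (2014), 1--23.

\bibitem{Go} N. Gozlan, \emph{A characterization of dimension free concentration in terms of transportation inequalities}, Ann. Probab. 37 (2009), 2480--2498.

\bibitem{GLNW} A. Guillin, W. Liu, B. Nectoux and L. Wu, \emph{From one particle to $N$ particles: uniform transport-information and log-Sobolev inequalities for Coulomb gases on the torus}, arXiv:2610.35350.

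\bibitem{HM} H. Hedenmalm and N. Makarov, \emph{Coulomb gas ensembles and Laplacian growth}, Proc. Lond. Math. Soc. 106 (2013), 859--907.

\bibitem{HPU} F. Hiai, D. Petz and Y. Ueda, \emph{Free transportation cost inequalities via random matrix approximation}, Probab. Theory Related Fields 130 (2004), 199--221.

\bibitem{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\db$ operator}, Acta Math. 113 (1965), 89--152.

\bibitem{JLM} B. Jancovici, J. L. Lebowitz and G. Manificat, \emph{Large charge fluctuations in classical Coulomb systems}, J. Stat. Phys. 72 (1993), 773--787.

\bibitem{Le} T. Lebl\'e, \emph{The two-dimensional one-component plasma is hyperuniform}, arXiv:2104.05109.

\bibitem{LP1} M. Ledoux and I. Popescu, \emph{Mass transportation proofs of free functional inequalities, and free Poincar\'e inequalities}, J. Funct. Anal. 257 (2009), 1175--1221.

\bibitem{LP} M. Ledoux and I. Popescu, \emph{The one dimensional free Poincar\'e inequality}, Trans. Amer. Math. Soc. 365 (2013), 4811--4849.

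\bibitem{MY} Ph. A. Martin and T. Yalcin, \emph{The charge fluctuations in classical Coulomb systems}, J. Stat. Phys. 22 (1980), 435--463.

\bibitem{Ma} B. Maurey, \emph{Some deviation inequalities}, Geom. Funct. Anal. 1 (1991), 188--197.

\bibitem{Ro} M. Rosenzweig, \emph{Uniform logarithmic Sobolev inequalities for the 2D Coulomb gas at the diffusive temperature scale}, arXiv:2608.24863.

\bibitem{ST} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem{Su} K. Suzuki, \emph{Spectral gap for unlabelled Ginibre interacting Brownian motion}, arXiv:2608.17437.

\bibitem{Ta} M. Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. 6 (1996), 587--600.

\bibitem{Th} E. Thoma, \emph{Overcrowding and separation estimates for the Coulomb gas}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{Vi} C. Villani, \emph{Topics in Optimal Transportation}, Amer. Math. Soc., 2003.

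\end{thebibliography}

\end{document}
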